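\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\prf{\noindent{\bf Proof.\ \,}}
\def\prfe{\hspace*{\fill} $\Box$\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\ad{\mathop{\rm ad}\nolimits}
\def\HS{{\rm HS}}
\def\cC{{\cal C}}
\def\cD{{\cal D}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cN{{\cal N}}
\def\cS{{\cal S}}
\def\cW{{\cal W}}
\def\ep{\varepsilon}

\begin{document}

\title{Stability of non-thermal steady states of many fermions
up to the collision time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the exact quantum dynamics of about $N$ fermions with a
smooth pair interaction in the mean-field scaling. Kinetic theory
predicts that a stable, non-thermal steady state of the mean-field
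equation survives until collisions take effect, at times of order
$N$. We prove that it survives up to times $N^{1-\delta}$, for every
$\delta>0$, for repulsive interactions, a large class of decreasing
equations of state, and kinetic energies with bounded velocity. This
includes relativistic and lattice fermions. For the non-relativistic
kinetic energy we reach $N^{2/3-\delta}$. Earlier estimates for these
systems end at times of order $\log N$. The proof carries the
energy-Casimir method over to the many-body system. There the Casimir
functionals are of size $N$ and are not conserved, but we show that
with bounded velocities they increase by at most $cN^\delta(1+|t|)$
for uncorrelated initial data.
\end{abstract}

\section{Introduction}

A dense gas of fermions, each of them weakly coupled to all the
others, evolves according to
\begin{equation} \label{vn}
i\hbar\,\frac{\partial \Gamma}{\partial t}=[H,\Gamma],\qquad H=T+V,
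\end{equation}
\begin{equation} \label{ham}
T=\sum_{i=1}^n \ep(p_i),\qquad
V=\sum_{i=1}^n U(x_i)+\frac{1}{2N}\sum_{i,j=1}^n w(x_i-x_j).
\end{equation}
Here $\Gamma=\Gamma_t$ is a density operator on the fermionic Fock
space over a one-particle space $\mathfrak h$, and (\ref{ham}) is the
action of $H$ on $n$ particles. The parameter $N\geq 2$ is the order of
magnitude of the particle number, and $\hbar=N^{-1/d}$. Positions lie
in the torus $\T^d=(\R/2\pi\Z)^d$, $d\geq1$. The exterior potential
$U$ and the pair potential $w(x)=\sum_{k\in\Z^d}\hat w_k e^{ik\cdot x}$
are smooth and real, and $w$ is even. We call $w$ repulsive if all
$\hat w_k\geq0$. The operator $\ep(p)$ multiplies $e^{ik\cdot x}$ by
$\ep(\hbar k)$, where $\ep\in C^\infty(\R^d)$ is non-negative and of
one of the following types:
\begin{itemize}
\item[(K1)] $\mathfrak h=L^2(\T^d)$, all derivatives of $\ep$ of order
$\geq1$ are bounded, and $|p|\leq c(1+\ep(p))$. The main example is
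$\ep(p)=\sqrt{1+|p|^2}$.
\item[(K2)] $1/\hbar$ is an integer, $\mathfrak h$ is the space of
functions on the $N$ lattice points $(2\pi\hbar\Z/2\pi\Z)^d$, and
$\ep$ is $\Z^d$-periodic.
\item[(K3)] $\mathfrak h=L^2(\T^d)$ and $\ep(p)=|p|^2$.
\end{itemize}
Throughout we put
\[
\kappa:=1\ \mbox{ for (K1) and (K2)},\qquad \kappa:=3/2\ \mbox{ for (K3)}.
\]

For large $N$ and bounded times the one-particle density matrix
$\gamma_t$ of $\Gamma_t$ is described by the Hartree equation. That
equation has many steady states $\gamma_*=f(h_*)$, where $h_*$ is the
self-consistent Hamiltonian and $f$ is an equation of state.
{\sc Markowich, Rein}, and {\sc Wolansky} \cite{MRW} showed, for the
Schr\"odinger-Poisson system, that such states are nonlinearly stable
if $f$ is decreasing; see \cite{LS} for infinitely extended gases.
For the system (\ref{vn}), on the other hand, only the Fermi-Dirac
distribution is a thermal equilibrium. According to the theory of
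{\sc Lenard} and {\sc Balescu} \cite{Ba,Le} the other steady states
are eroded by collisions, but only on the time scale $t\sim N$. They
are therefore called quasi-stationary, cf.\ \cite{BGM}. The problem
which we address is to prove, from the Hamiltonian dynamics, that they
do live that long.

The known results fall far short of this time scale. The quantitative
derivations of the Hartree dynamics for fermions
\cite{BJPSS,BPS1,BPS2,EESY,FPS} rest on short-time expansions or on
Gronwall's lemma, and they give no information beyond $t\sim\log N$.
For classical particles the logarithmic time is the true limit near
unstable states \cite{HN}. Near stable ones {\sc Caglioti} and
{\sc Rousset} \cite{CR1,CR2} reached times of order $N^{1/8}$. Their
work is the closest to ours, and the idea of using nonlinear stability
of the limit equation to prolong the mean-field approximation is
theirs. The Lenard-Balescu correction itself has been justified up to
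times $N^r$ with small $r$ near thermal equilibrium \cite{DSR}, and on
the scale $t\sim N$ for simplified models \cite{BL,DL}. For fermions
in the different, weak-coupling scaling we refer to \cite{MNST}.

We prove the following. Let $w$ be repulsive, let $f$ be a decreasing
function from the class specified in Section~2, and let $\Gamma_0$ be
the uncorrelated (quasi-free) state with density matrix $\gamma_*$.
Then for every $\delta>0$,
\begin{equation} \label{intro}
\frac1N\,\|\gamma_t-\gamma_*\|_\HS^2\leq
c_\delta\,\frac{(1+|t|)^\kappa}{N^{1-\delta}},\qquad t\in\R .
\end{equation}
Note that $\|\gamma_*\|_\HS^2$ is of order $N$. The steady state may
be spatially inhomogeneous, and the initial state may be perturbed.
Under a further condition on $f$ the same bound holds for the relative
entropy per particle of the full many-body state. For (K1) and (K2)
this establishes the predicted lower bound on the lifetime, up to an
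arbitrarily small power of $N$. We know of no earlier result of this
kind for a Hamiltonian mean-field particle system in a non-thermal
state. For (K3) we obtain the lifetime $N^{2/3-\delta}$, which is
presumably not optimal. We do not prove that relaxation does set in
at $t\sim N$, and we treat neither singular potentials nor classical
particles.

Our approach is that of \cite{MRW}, which goes back to {\sc Arnol'd}
\cite{Ar}: One adds to the energy a Casimir functional
$\Tr C(\gamma)$, with $C$ obtained from $f$ by convex conjugacy, and
the sum is minimal at $\gamma_*$. The obstacle is that
$\Tr C(\gamma_t)$ is conserved by the Hartree equation but not by
(\ref{vn}). However, it suffices to control its {\em increase}. We
approximate $e^{-itH/\hbar}$ by a superposition of evolutions without
interaction, each of which conserves all Casimir functionals, and we
show that the increase is bounded by the {\em logarithm} of the total
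weight of this superposition. Such superpositions originate with the
Hubbard-Stratonovich transformation \cite{Hu}. Their weight is closely
related to the Gaussian extent, which measures the cost of simulating
fermionic circuits \cite{DK}. What we add is a bound on the weight in
the mean-field regime, and its use for Casimir functionals.

The paper proceeds as follows. Section~2 introduces the states, the
Casimir functions, and the steady states, and it contains two
auxiliary inequalities. In Section~3 we state the stability theorem
and reduce it to the estimate for the Casimir functionals. The
superposition is constructed in Section~4, and the Casimir estimate is
derived from it in Section~5. These last two sections involve neither
a steady state nor a sign condition on $w$.

\section{Preliminaries}

For an operator $a$ and a unitary $u$ on $\mathfrak h$ we denote by
$\cN(a)$ and $\cG(u)$ the operators which act on $n$ particles as
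$\sum_{i=1}^n a_i$ and $u^{\otimes n}$. Thus $\cN:=\cN(1)$ is the
particle number, and
\[
\cG(u)\cG(u')=\cG(uu'),\quad e^{i\cN(a)}=\cG(e^{ia}),\quad
\cG(u)^*\cN(a)\cG(u)=\cN(u^*au)
\]
for self-adjoint $a$. The one-particle density matrix $\gamma$ of a
state $\Gamma$ is defined by $\Tr[a\gamma]=\Tr[\cN(a)\Gamma]$, and
$0\leq\gamma\leq1$. We fix positive numbers $M_0,M_1,\ldots$ and let
$\cS$ be the set of density operators $\Gamma$ which commute with
$\cN$ and satisfy
\begin{equation} \label{moments}
\Tr\left[(\cN/N)^m\,\Gamma\right]
+\frac1N\Tr\left[(1+\ep(p))^m\gamma\right]\leq M_m,\qquad m\geq1 .
\end{equation}
This condition is imposed on initial data only. Constants $c$ may
depend on $d,\ep,U,w,(M_m)$, on $\delta$ and $f$, and on the order of
the moments or derivatives at hand. They never depend on $N$, $t$, or
the state.

In all three cases $\Tr(1+\ep(p))^{-d-1}\leq cN$. Hence by the
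Cauchy-Schwarz inequality,
\begin{equation} \label{sqrt}
\Tr\sqrt\gamma\leq cN,\qquad \Gamma\in\cS .
\end{equation}
The distribution of $\cN$, the energy, and the entropy
$S(\Gamma)=-\Tr[\Gamma\log\Gamma]$ are conserved by (\ref{vn}). Since
$|V|\leq c(\cN+\cN^2/N)$, a solution starting in $\cS$ has finite
kinetic energy at all times. With
\[
\sigma(x):=x\log x+(1-x)\log(1-x),\qquad 0\leq x\leq1,
\]
the Gibbs variational principle then gives
$-\Tr\sigma(\gamma_t)\leq\Tr[\ep(p)\gamma_t]+\Tr e^{-\ep(p)}<\infty$.

Let $0\leq g\leq1$ be of trace class, with an orthonormal basis of
eigenvectors $\varphi_j$ and eigenvalues $y_j$. The {\em quasi-free
state} $\omega_g$ is the state in which the orbitals $\varphi_j$ are
occupied independently with probabilities $y_j$. We write
$S(\Gamma|\omega)=\Tr[\Gamma(\log\Gamma-\log\omega)]$ for the relative
entropy. The correlations in $\Gamma$ are measured, as in \cite{GM},
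by
\[
I(\Gamma):=S(\Gamma|\omega_\gamma)=-\Tr\sigma(\gamma)-S(\Gamma)\geq0 .
\]
Let $\gamma$ have eigenvectors $\psi_i$ and eigenvalues $x_i$. Since
$\log\omega_g$ is an affine function of the occupation numbers,
\begin{equation} \label{chain}
S(\Gamma|\omega_g)=I(\Gamma)
+\sum_{i,j}|\langle\psi_i,\varphi_j\rangle|^2\,\sigma(x_i|y_j).
\end{equation}
Here $\sigma(x|y):=\sigma(x)-\sigma(y)-\sigma'(y)(x-y)$. For
$y\in\{0,1\}$ this means $0$ if $x=y$ and $\infty$ otherwise.

A function $C:[0,1]\to\R$ belongs to the {\em Casimir class} $\cC$ if
\begin{itemize}
\item[(i)] $C$ is continuous and convex with $C(0)=0$,
\item[(ii)] $\sigma-C$ is convex.
\end{itemize}
Such a function has a locally Lipschitz derivative on $]0,1[$ with
$0\leq C''(x)\leq1/(x(1-x))$. Moreover,
\begin{equation} \label{csize}
-c\sqrt x\leq\sigma(x)\leq C(x)-C(1)\,x\leq0,
\end{equation}
so that $\Tr C(\gamma_t)$ is finite along our solutions.

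We need two consequences of standard inequalities.

\begin{lemma} \label{horn}
Let $0\leq g\leq1$ and $\alpha\geq0$ be of trace class, with
eigenvalues $y_j$ and $\alpha_j$ listed in decreasing order. Then
\[
\Tr\left[\omega_g\,e^{\cN(\alpha)}\right]\leq
\prod_j\left(1-y_j+y_je^{\alpha_j}\right).
\]
\end{lemma}

\prf
The left hand side equals $\det(1+g(e^\alpha-1))=\prod_j(1+s_j^2)$,
where $s_j$ are the singular values of $(e^\alpha-1)^{1/2}g^{1/2}$.
Horn's inequality \cite[Ch.~1]{Si} states that
$\sum_j\phi(s_j(ab))\leq\sum_j\phi(s_j(a)s_j(b))$ for compact $a,b$,
provided $\phi\geq0$ is increasing and $r\mapsto\phi(e^r)$ is convex.
We apply it with $\phi(s)=\log(1+s^2)$.
\prfe

\begin{lemma} \label{entropy}
Let $\Gamma,\omega$ be states, $\|A\|\leq1$, and let $B$ be bounded
and self-adjoint. Then
\[
\Tr[A\Gamma A^*B]\leq S(\Gamma|\omega)
+\log\left(1+\Tr[A\omega A^*e^B]\right).
\]
\end{lemma}

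\prf
Let $E$ be the spectral measure of $B$. Then
$A^*E(\cdot)A+(1-A^*A)\delta_0$ is a normalized, positive
operator-valued measure on $\R$. Let $P$ and $Q$ be its distributions
in the states $\Gamma$ and $\omega$. Relative entropy does not
increase under measurements \cite{OP}, so
$S(P|Q)\leq S(\Gamma|\omega)$. The claim now follows from the
classical inequality $\int b\,dP(b)\leq S(P|Q)+\log\int e^b\,dQ(b)$.
\prfe

We turn to the steady states. An {\em equation of state} is a
Lipschitz function $f:\R\to[0,1]$ with $f(-\infty)=1$, $f(\infty)=0$,
and
\begin{equation} \label{eos}
-f'\geq\beta f(1-f)\quad\mbox{a.e., for some }\beta>0 .
\end{equation}
Then $f$ is strictly decreasing where $0<f<1$, and
$f(s)\leq ce^{-\beta s}$. A {\em steady state} is an operator
$\gamma_*$ with $\Tr\gamma_*\leq M_0N$ such that
\begin{equation} \label{steady}
\gamma_*=f(h_*),\qquad h_*=\ep(p)+U+V_*-\mu,
\end{equation}
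where the Fermi level satisfies $|\mu|\leq M_0$ and
\[
V_*(x)=\frac1N\sum_k\hat w_k\,\bar r_k\,e^{ik\cdot x},\qquad
r_k:=\Tr[e^{ik\cdot x}\gamma_*],
\]
is the mean-field potential of $\gamma_*$. We abbreviate
$\omega_*:=\omega_{\gamma_*}$.

\begin{remark} \label{examples} {\rm
\begin{itemize}
\item[(a)] Examples are the polytropes $f(s)=\min\{1,(1-s)_+^q\}$ with
$q\geq1$, and $f=1/(1+e^G)$ with $\beta\leq G'\leq\beta'$. Among these
only the latter ones with affine $G$ are thermal.
\item[(b)] If $U=0$, then $\gamma_*=f(\ep(p))$ solves (\ref{steady}),
with $V_*$ constant and $\mu=V_*$. For general $U$ and repulsive $w$,
solutions are obtained as in \cite{MRW}, by maximizing the concave
functional $-\frac N2\sum_k|\hat v_k|^2/\hat w_k-\Tr F(\ep(p)+U+v-\mu)$
over potentials $v$, where $F(s)=\int_s^\infty f$. We make no use of
this construction.
\item[(c)] We have $\omega_*\in\cS$ if $M_1,M_2,\ldots$ are chosen
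large enough, independently of $N$. Indeed, in this state $\cN$ is a
sum of independent Bernoulli variables with mean at most $M_0N$, which
takes care of the first term in (\ref{moments}). The Fourier
coefficients of $U+V_*$ decay rapidly, uniformly in $N$, and
$1+\ep(p+\hbar k)\leq c(1+|k|)^2(1+\ep(p))$. So multiplication by
$U+V_*$ is uniformly bounded in each norm $\|(1+\ep(p))^m\cdot\|$. By
induction on $m$, a normalized eigenvector of $h_*$ with eigenvalue
$e_j$ satisfies $\|(1+\ep(p))^m\varphi_j\|\leq c(1+|e_j|)^m$. Finally,
by the min-max principle,
\[
\sum_jf(e_j)(1+|e_j|)^m\leq c\Tr(1+\ep(p))^{-d-1}\leq cN .
\]
\end{itemize}}
\end{remark}

The Casimir function which belongs to $f$ is, as in \cite{MRW},
\[
C_f(x):=-\int_0^xf^{-1}(y)\,dy,\qquad 0\leq x\leq1 .
\]
Condition (\ref{eos}) says that $\sigma'-\beta C_f'$ is increasing on
$]0,1[$. Since $C_f'$ is increasing too, the integral converges and
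$\beta C_f\in\cC$. We define the {\em energy-Casimir functional}
\[
\cH_C(\Gamma):=\cD(\gamma)+\cW(\Gamma),
\]
where
\begin{align*}
\cD(\gamma)&:=\Tr\left[C_f(\gamma)+h_*\gamma\right]
-\Tr\left[C_f(\gamma_*)+h_*\gamma_*\right],\\
\cW(\Gamma)&:=\frac1{2N}\sum_k\hat w_k
\Tr\left[\,|\cN(e^{ik\cdot x})-r_k|^2\,\Gamma\right].
\end{align*}
The term $\cW$ is the field energy of the deviation from the steady
density. The pair interaction in (\ref{ham}) equals
$\frac1{2N}\sum_k\hat w_k|\cN(e^{ik\cdot x})|^2$, so by expanding the
square we find that
\begin{equation} \label{encas}
\cH_C(\Gamma)=\Tr[(H-\mu\cN)\Gamma]+\Tr C_f(\gamma)+\mbox{const},
\end{equation}
with a constant which does not depend on $\Gamma$.

\section{Stability}

Our main result reads as follows.

\begin{theorem} \label{stability}
Let $w$ be repulsive, let $\gamma_*$ be a steady state with equation
of state $f$, and let $\delta>0$. Every solution of (\ref{vn}) with
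$\Gamma_0\in\cS$ satisfies, for all $t\in\R$,
\begin{equation} \label{stab1}
\frac{\|\gamma_t-\gamma_*\|_\HS^2}{2\|f'\|_\infty}+\cW(\Gamma_t)
\leq\cH_C(\Gamma_0)+\frac1\beta I(\Gamma_0)+cN^\delta(1+|t|)^\kappa .
\end{equation}
If in addition $-f'\leq\beta'f(1-f)$ a.e.\ for some $\beta'$, then
\begin{equation} \label{stab2}
S(\Gamma_t|\omega_*)\leq\beta'\,\cH_C(\Gamma_0)
+\Bigl(1+\frac{\beta'}\beta\Bigr)I(\Gamma_0)+cN^\delta(1+|t|)^\kappa .
\end{equation}
For $\Gamma_0=\omega_*$ we have $I(\Gamma_0)=0$ and
$\cH_C(\Gamma_0)\leq c$.
\end{theorem}

In particular, (\ref{intro}) holds. More generally, if
$\cH_C(\Gamma_0)+I(\Gamma_0)=o(N)$, then the left hand sides remain
$o(N)$ for $|t|\leq N^{a}$, whenever $a<1/\kappa$. The role of the
conservation of the Casimir functionals is taken over by the next
estimate, which we prove in Sections~4 and~5.

\begin{theorem} \label{casimir}
Let $\delta>0$; the potential $w$ need not be repulsive. There is a
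constant $c$ such that for all $C\in\cC$ and all solutions of
(\ref{vn}) with $\Gamma_0\in\cS$,
\[
\Tr C(\gamma_t)\leq\Tr C(\gamma_0)+I(\Gamma_0)
+cN^\delta(1+|t|)^\kappa,\qquad t\in\R .
\]
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{stability}.\ \,}
Let $(\psi_i,x_i)$ and $(\varphi_j,e_j)$ be complete systems of
eigenvectors and eigenvalues of $\gamma_t$ and $h_*$. Then
\begin{equation} \label{dsum}
\cD(\gamma_t)=\sum_{i,j}|\langle\psi_i,\varphi_j\rangle|^2\,D(x_i,e_j),
\end{equation}
where
\[
D(x,s):=C_f(x)-C_f(f(s))+s\,(x-f(s))
=\int_{f(s)}^x\left(s-f^{-1}(y)\right)dy .
\]
Each of the four sums which make up (\ref{dsum}) converges absolutely.
The integrand has the sign of $y-f(s)$, and its modulus is at least
$|y-f(s)|/\|f'\|_\infty$. Therefore
$D(x,s)\geq(x-f(s))^2/(2\|f'\|_\infty)$, and the left hand side of
(\ref{stab1}) is at most $\cH_C(\Gamma_t)$. By (\ref{encas}) and the
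conservation of energy and particle number,
\begin{equation} \label{change}
\cH_C(\Gamma_t)-\cH_C(\Gamma_0)=\Tr C_f(\gamma_t)-\Tr C_f(\gamma_0).
\end{equation}
Theorem~\ref{casimir} for $\beta C_f$ now yields (\ref{stab1}).

Under the additional assumption we have $0<f<1$ everywhere, and
$\beta'C_f-\sigma$ is convex. Since $C_f'(f(s))=-s$, this implies
$\sigma(x|f(s))\leq\beta'D(x,s)$. By (\ref{chain}), (\ref{dsum}), and
$\cW\geq0$,
\begin{equation} \label{relent}
S(\Gamma_t|\omega_*)\leq I(\Gamma_t)+\beta'\,\cH_C(\Gamma_t).
\end{equation}
To bound $I(\Gamma_t)$ we use a second Casimir function,
$\tilde C:=\beta C_f-(\beta/\beta')\sigma$. It is convex, and so is
$\sigma-\tilde C=(\sigma-\beta C_f)+(\beta/\beta')\sigma$, hence
$\tilde C\in\cC$. Conservation of $S(\Gamma_t)$, (\ref{change}), and
Theorem~\ref{casimir} give
\begin{align*}
I(\Gamma_t)-I(\Gamma_0)
&=\Tr\sigma(\gamma_0)-\Tr\sigma(\gamma_t)\\
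&=\frac{\beta'}\beta\left(\Tr\tilde C(\gamma_t)-\Tr\tilde C(\gamma_0)\right)
-\beta'\left(\cH_C(\Gamma_t)-\cH_C(\Gamma_0)\right)\\
&\leq\frac{\beta'}\beta I(\Gamma_0)+cN^\delta(1+|t|)^\kappa
-\beta'\left(\cH_C(\Gamma_t)-\cH_C(\Gamma_0)\right).
\end{align*}
Together with (\ref{relent}) this is (\ref{stab2}).

Finally, $I(\omega_*)=\cD(\gamma_*)=0$, and by Wick's rule
\[
\cW(\omega_*)=\frac1{2N}\sum_k\hat w_k
\Tr\left[e^{-ik\cdot x}(1-\gamma_*)e^{ik\cdot x}\gamma_*\right]
\leq\frac12\,w(0)\,M_0 .
\]
\prfe

\section{Superpositions of one-body evolutions}

In this section we approximate the propagator by a superposition of
operators $\cG(u)$ with a small total weight.

\begin{theorem} \label{super}
Let $0<\delta\leq1$, $\Gamma_0\in\cS$, and $|t|\leq N$. Put
$\theta:=N^{\delta/(d+5)}$, and let $\Pi$ be the projection onto
$\cN\leq\theta N$. There exist an integer $J$, a continuous family
$(u(s))_{s\in\R^J}$ of unitaries on $\mathfrak h$, and
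$\phi\in L^1(\R^J)$ such that
\[
A:=\int_{\R^J}\Pi\,\cG(u(s))\,\phi(s)\,ds
\]
satisfies $\|A\|\leq1$ and
\[
\|(e^{-itH/\hbar}-A)\Gamma_0^{1/2}\|_\HS\leq cN^{-3},\qquad
\log\|\phi\|_1\leq cN^\delta(1+|t|)^\kappa .
\]
\end{theorem}

We keep this notation for the rest of the section. The proof uses a
splitting of $H$ into $T$ and $V$ with time steps which are much
longer than $\hbar$. This is possible because every commutator gains a
factor $\hbar$, with constants independent of the number of particles.

\begin{lemma} \label{comm}
Let $R\geq\theta$, and let $\tilde\ep$ be real, smooth, and bounded,
$\Z^d$-periodic in case (K2), with
\begin{equation} \label{speed}
\|\partial^\nu\tilde\ep\|_\infty\leq c_\nu R,\qquad|\nu|\geq1 .
\end{equation}
Let $\tilde T:=\cN(\tilde\ep(p))$. Then for $q\geq1$ and
$Y_0,\ldots,Y_q\in\{\tilde T,V\}$,
\[
\left\|[Y_q,[\ldots,[Y_1,Y_0]\ldots]]\,\Pi\right\|
\leq c\,(\hbar R)^q\,\theta^2N .
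\]
The constant depends on $\tilde\ep$ only through the numbers $c_\nu$.
\end{lemma}

\prf
Fix $n\leq\theta N$, and let $x,p$ denote the $dn$ position and
momentum variables. To a family $b=(b_\xi)_{\xi\in\Z^{dn}}$ of smooth
functions on $\R^{dn}$, periodic in case (K2), we associate the
operator $B=\sum_\xi e^{i\xi\cdot x}b_\xi(p)$. With $|\xi|$ the
$\ell^1$ norm we define
\[
|g|_m:=\sum_{j=0}^m\ \sum_{l_1,\ldots,l_j=1}^{dn}
\|\partial_{l_1}\cdots\partial_{l_j}g\|_\infty,\qquad
[b]_m:=\sum_\xi(1+|\xi|)^m\,|b_\xi|_m .
\]
Then $\|B\|\leq[b]_0$, and
\[
|gg'|_m\leq2^m|g|_m|g'|_m,\qquad
|g(\cdot+\hbar\xi)-g|_m\leq\hbar\sum_l|\xi_l|\,|\partial_lg|_m .
\]
Moreover, $g(p)e^{i\xi\cdot x}=e^{i\xi\cdot x}g(p+\hbar\xi)$.

The commutator $[\tilde T,B]$ is associated to the family
$b'_\xi=(\tilde T(\cdot+\hbar\xi)-\tilde T)\,b_\xi$. Each
$\partial_l\tilde T$ depends on $d$ variables only, so
$|\partial_l\tilde T|_m\leq cR$, and $[b']_m\leq c\hbar R\,[b]_{m+1}$.

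The potential $V$ consists of $n$ terms $U$ and $n^2$ terms $w/(2N)$.
A given coordinate occurs in one of the former and in at most $2n$ of
the latter. Hence its Fourier coefficients satisfy
\[
[\hat V]_m\leq c\theta^2N,\qquad
\max_l\sum_\zeta(1+|\zeta|)^m|\zeta_l|\,|\hat V_\zeta|\leq c\theta .
\]
The commutator
\[
[V,B]=\sum_{\xi,\zeta}\hat V_\zeta\,e^{i(\xi+\zeta)\cdot x}
\left(b_\xi(p)-b_\xi(p+\hbar\zeta)\right)
\]
is therefore associated to a family $b''$ with
\[
[b'']_m\leq c\hbar\theta\sum_\xi(1+|\xi|)^m\sum_l|\partial_lb_\xi|_m
\leq c\hbar R\,[b]_{m+1}.
\]
Since $[Y_1,Y_0]$ is zero or $\pm[\tilde T,V]$, we may assume that
$Y_0=V$. The claim follows by applying these estimates $q$ times.
\prfe

The next lemma reduces all cases to a kinetic energy as in
Lemma~\ref{comm}. It is the only place where (K3) causes a loss.

\begin{lemma} \label{cutoff}
Let $R:=\theta^3(1+|t|)^{\kappa-1}$. There is a function $\tilde\ep$
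as in Lemma~\ref{comm}, with $c_\nu$ independent of $N$, $t$, and
$\Gamma_0$, such that $\tilde H:=\tilde T+V$ satisfies
\[
\|(e^{-itH/\hbar}-e^{-it\tilde H/\hbar})\,\Pi\,\Gamma_0^{1/2}\|_\HS
\leq cN^{-3}.
\]
\end{lemma}

\prf
For (K2) we take $\tilde\ep=\ep$. Let $\chi\in C_c^\infty(\R^d)$ with
$0\leq\chi\leq1$ and $\chi=1$ on the unit ball. For (K1) we take
$\tilde\ep(p)=\ep(p)\chi(p/\varrho)$. Since $\ep$ grows at most
linearly, (\ref{speed}) holds uniformly in $\varrho\geq1$. As
$\varrho\to\infty$ we have $\tilde H\to H$ on the trigonometric
polynomials, which form a core in each sector. So the propagators
converge strongly, and it suffices to choose $\varrho$ large.

For (K3) we take $\tilde\ep(p)=|p|^2\chi(p/R)$, which satisfies
(\ref{speed}). We have to show that no particle reaches the momentum
$R$ before time $t$.

\noindent{\em Weighted norms:}
Fix $1\leq n\leq\theta N$. We work with smooth functions on
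$\T^{dn}$, without symmetry; this space is invariant under
$e^{-isH/\hbar}$. Let
\[
V_1:=U(x_1)+\frac1N\sum_{j\geq2}w(x_1-x_j),\quad
X:=c_0\theta+|p_1|^2,\quad h:=X+V_1,
\]
where $c_0\geq1$ is so large that $h\geq\theta$. Up to a constant, $h$
is the energy of the first particle. Let $Q:=1+T/N$ and
$\|\Phi\|_{a,b}:=\|X^aQ^b\Phi\|$ for integers $a,b\geq0$. A shift of
$p$ by $\hbar\xi$ increases $X$ and $Q$ by at most the factor
$2(1+|\xi|)^2$. Hence multiplication by a function $v$ satisfies
$\|v\Phi\|_{a,b}\leq c\,[\hat v]_{2a+2b}\|\Phi\|_{a,b}$. In each of
these norms $V_1$ is thus bounded by $c\theta$, $V/N$ by $c\theta^2$,
and $\nabla_jV_1$, $\Delta_jV_1$ with $j\geq2$ by $c/N$. We write
$X=h-V_1$ and $Q=H/N+1-V/N$, and obtain by induction on $m$ that
\begin{equation} \label{equiv1}
\|h^m\Phi\|_{a,b}\leq c\|\Phi\|_{a+m,b},\qquad
\|X^m\Phi\|\leq c\|h^m\Phi\|,
\end{equation}
\begin{equation} \label{equiv2}
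\|Q^m\Phi\|\leq c\sum_{j=0}^m\theta^{2(m-j)}\|(H/N)^j\Phi\|
\leq c\theta^{2m}\|Q^m\Phi\| .
\end{equation}

\noindent{\em Growth of the energy of one particle:}
Since $V-V_1$ does not depend on $x_1$,
\[
\frac i\hbar[H,h]=\sum_{j\geq2}
\left(2\nabla_jV_1\cdot p_j-i\hbar\Delta_jV_1\right).
\]
By the Cauchy-Schwarz inequality and $n+T\leq\theta NQ$,
\[
\frac1\hbar\|[H,h]\Phi\|_{a,b}
\leq\frac cN\sum_j\|(1+|p_j|)\Phi\|_{a,b}
\leq c\theta\|\Phi\|_{a,b+1}.
\]
Let $\Psi_s=e^{-isH/\hbar}\Psi_0$. The middle expression in
(\ref{equiv2}) is conserved, so
$\|Q^m\Psi_s\|\leq c\theta^{2m}\|Q^m\Psi_0\|$. We use
$[H,h^m]=\sum_{a<m}h^a[H,h]h^{m-1-a}$, (\ref{equiv1}), and H\"older's
inequality in momentum space to find
\begin{align*}
\Bigl|\frac d{ds}\|h^m\Psi_s\|\Bigr|
&\leq\frac1\hbar\|[H,h^m]\Psi_s\|\leq c\theta\|X^{m-1}Q\Psi_s\|\\
&\leq c\theta^3\|h^m\Psi_s\|^{1-1/m}\|Q^m\Psi_0\|^{1/m}.
\end{align*}
Consequently,
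\begin{equation} \label{growth}
\|X^m\Psi_s\|\leq c\|X^m\Psi_0\|+c\,(\theta^3|s|)^m\|Q^m\Psi_0\| .
\end{equation}

\noindent{\em Comparison of the propagators:}
We diagonalize $\Pi\Gamma_0$ sector by sector. By (\ref{moments}), its
eigenvectors $\Psi_0$ with non-zero eigenvalue are smooth. The sums of
$\|X^m\Psi_0\|^2$ and $\|Q^m\Psi_0\|^2$, weighted by the eigenvalues,
are at most $cN\theta^{2m}$; for the second sum we use
$T^{2m}\leq n^{2m-1}\sum_i|p_i|^{4m}$. By (\ref{growth}) the weighted
sum of $\|X^m\Psi_s\|^2$ is at most
$cN(\theta^4(1+|t|))^{2m}=cN(R/\theta)^{4m}$ for $|s|\leq|t|$. Now
$0\leq|p_1|^2-\tilde\ep(p_1)\leq R^{2-2m}X^m$, and by antisymmetry
\[
\|(T-\tilde T)\Psi_s\|\leq\theta N\,R^{2-2m}\|X^m\Psi_s\| .
\]
Duhamel's formula bounds the norm in the lemma by
$c|t|\hbar^{-1}N^{3/2}R^2\theta^{1-2m}\leq cN^5\theta^{7-2m}$. This is
at most $cN^{-3}$ for large $m$.
\prfe

\noindent{\bf Proof of Theorem~\ref{super}.\ \,}
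By (\ref{moments}),
$\|(1-\Pi)\Gamma_0^{1/2}\|_\HS^2\leq M_m\theta^{-m}$ for all $m$. In
view of Lemma~\ref{cutoff} it suffices to approximate
$e^{-it\tilde H/\hbar}$ on the range of $\Pi$, up to $cN^{-3}$ in
operator norm, by a unitary operator of the required form. All
operators below are restricted to this range, where they are bounded.

\noindent{\em Splitting:}
Let $Z_j:=-i\tilde T/\hbar$ for odd $j$ and $Z_j:=-iV/\hbar$ for even
$j$. By \cite{Su} there exist, for each $q\geq1$, real numbers
$a_1,\ldots,a_r$ which depend only on $q$, such that the power series
of
\[
P(\tau):=e^{\tau a_1Z_1}\cdots e^{\tau a_rZ_r}
\]
and of $e^{\tau(Z_1+Z_2)}$ agree up to and including the order
$\tau^q$. We recall from \cite{CSTWZ} how the error is bounded by
commutators. We have $P'(\tau)=G(\tau)P(\tau)$ with
\[
G(\tau)=\sum_{j=1}^ra_j\,e^{\tau a_1\ad Z_1}\cdots
e^{\tau a_{j-1}\ad Z_{j-1}}Z_j=Z_1+Z_2+O(\tau^q).
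\]
Expand the exponentials by Taylor's formula, the innermost one first,
and stop whenever the total degree in $\tau$ reaches $q$. The maps
$e^{s\ad Z_j}$ are isometries. So $G(\tau)$ is a polynomial of degree
less than $q$, plus a remainder which is bounded by $c|\tau|^q$ times
the largest norm of a $q$-fold commutator of $Z_1,Z_2$. The polynomial
must equal $Z_1+Z_2$. By Lemma~\ref{comm} and Duhamel's formula,
\[
\|P(\tau)-e^{-i\tau\tilde H/\hbar}\|
\leq c\,|\tau|\,(R|\tau|)^q\,\theta^2N/\hbar .
\]
We take $\ell:=\lceil\theta R(1+|t|)\rceil$ steps of length
$\tau:=t/\ell$. Since all factors are unitary, the errors add up:
\[
\|P(\tau)^\ell-e^{-it\tilde H/\hbar}\|\leq cN^3\theta^{2-q}\leq cN^{-3},
\]
provided $q$ is large enough in terms of $\delta$ and $d$.

\noindent{\em Factorization of the potential steps:}
All terms in
\[
V=\cN(U)+\frac1{2N}\sum_k\hat w_k
\left(\cN(\cos k\cdot x)^2+\cN(\sin k\cdot x)^2\right)
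\]
commute. Omitting those with $|k|>\theta$ changes $V$ by at most
$cN\theta^{-m}$ in norm, for every $m$. It therefore changes
$P(\tau)^\ell$ by at most $cN^{-3}$. Let $A$ be the resulting unitary
operator, extended by zero to the range of $1-\Pi$. It is a product of
operators $\cG(u)$ and of $J\leq c\ell\theta^d$ operators
$e^{i\lambda\cN(v)^2}$. Here $v$ is a real function with $|v|\leq1$,
and $\lambda\in\R$ with $|\lambda|\leq c/(N\hbar)\leq c$.

Let $\chi\in C_c^\infty(\R)$ be equal to one on $[-1,1]$, and write
\[
g(y):=\chi(y)\,e^{i\lambda\theta^2N^2y^2}=\int e^{isy}\,\hat g(s)\,ds .
\]
Then $\|\hat g\|_1\leq c\|g\|_{H^1}\leq cN^4$. Since
$\|\cN(v)\Pi\|\leq\theta N$,
\[
e^{i\lambda\cN(v)^2}\,\Pi
=\int\Pi\,\cG\bigl(e^{isv/(\theta N)}\bigr)\,\hat g(s)\,ds .
\]
We insert this formula for each of the $J$ factors. Then $A$ takes the
required form, $\phi$ is the tensor product of the functions $\hat g$,
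and
\[
\log\|\phi\|_1\leq cJ\log N
\leq c\,\theta^{d+4}(1+|t|)^\kappa\log N\leq cN^\delta(1+|t|)^\kappa .
\]
\prfe

\begin{remark}{\rm
Quantum mechanics enters where the errors of the individual steps are
added. Errors in classical trajectories may instead be amplified
exponentially, and for this reason the argument does not apply to
Newtonian particles.}
\end{remark}

\section{The estimate for the Casimir functionals}

It remains to deduce Theorem~\ref{casimir} from Theorem~\ref{super}.
We linearize $\Tr C$ by convexity, at time $t$ and at time $0$. The
convexity of $C$ and of $\sigma-C$ ensures that the two resulting
sequences of eigenvalues are ordered in the same way, so that
Lemma~\ref{horn} applies.

\medskip

\noindent{\bf Proof of Theorem~\ref{casimir}.\ \,}
We may assume that $\delta\leq1$. Since $\Tr\gamma_t=\Tr\gamma_0$,
adding a linear function to $C$ does not affect the assertion. By
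(\ref{csize}) and (\ref{sqrt}),
$\Tr C(\gamma_t)-\Tr C(\gamma_0)\leq cN$, so we may also assume that
$|t|\leq N$.

\noindent{\em Reduction to bounded slope:}
Let $\eta:=N^{-2}$. Define $C_1\in\cC$ by $C_1=0$ near $0$ and
$C_1''=C''\,{\bf 1}_{[\eta,1-\eta]}$. Then $C_1\in C^1([0,1])$ and
$0\leq C_1'\leq4\log N$. Up to a linear function, $C-C_1$ equals
\[
C_2(x):=-\int_{[0,\eta]\cup[1-\eta,1]}
\min\{x,y\}\left(1-\max\{x,y\}\right)C''(y)\,dy .
\]
The integrand lies between $0$ and $\min\{1,x/y\}\leq\sqrt{x/y}$, and
hence $-4\sqrt{\eta x}\leq C_2(x)\leq0$. By (\ref{sqrt}),
$\Tr C_2(\gamma_t)-\Tr C_2(\gamma_0)\leq c$. From now on we may
therefore assume that $C=C_1$. All sums below then have only finitely
many non-zero terms.

\noindent{\em A comparison state:}
Let $x_j$ and $y_j$ be the eigenvalues of $\gamma_t$ and $\gamma_0$ in
decreasing order. The operator $\alpha:=C'(\gamma_t)\geq0$ has finite
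rank, and its eigenvalues $\alpha_j=C'(x_j)$ are decreasing. Put
\[
b_j:=C'(y_j),\qquad z_j:=1-y_j+y_je^{-b_j},\qquad
\tilde y_j:=y_je^{-b_j}/z_j .
\]
If $0<y_j<1$, then $\sigma'(\tilde y_j)=\sigma'(y_j)-C'(y_j)$, and
otherwise $\tilde y_j=y_j$. Since $\sigma-C$ is convex, the numbers
$\tilde y_j$ are decreasing as well. Let $g$ have the eigenvectors of
$\gamma_0$ and the eigenvalues $\tilde y_j$. By (\ref{chain}),
\begin{equation} \label{tilt}
S(\Gamma_0|\omega_g)=I(\Gamma_0)+\sum_j\left(y_jb_j+\log z_j\right).
\end{equation}

\noindent{\em The linear estimate:}
Let $A$ and $\phi$ be as in Theorem~\ref{super}, and let
$K=cN^\delta(1+|t|)^\kappa$ be the bound for $\log\|\phi\|_1$. Put
\[
L:=\sum_j\log\left(1-\tilde y_j+\tilde y_je^{\alpha_j}\right)\geq0 .
\]
For every unitary $u$ the operator $u^*\alpha u$ has the eigenvalues
$\alpha_j$, so by Lemma~\ref{horn},
\[
\|e^{\cN(\alpha)/2}\,\Pi\,\cG(u)\,\omega_g^{1/2}\|_\HS^2
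\leq\Tr\left[\omega_g\,e^{\cN(u^*\alpha u)}\right]\leq e^L .
\]
The triangle inequality for the Hilbert-Schmidt norm gives
\[
\Tr\left[A\omega_gA^*e^{\cN(\alpha)}\right]
=\|e^{\cN(\alpha)/2}A\,\omega_g^{1/2}\|_\HS^2\leq e^{L+2K}.
\]
We apply Lemma~\ref{entropy} with $B=(\cN(\alpha)-L-2K)\Pi$. Since
$A=\Pi A$ and $\Tr[A\Gamma_0A^*]\leq1$, we obtain
\[
\Tr[A\Gamma_0A^*\cN(\alpha)]\leq S(\Gamma_0|\omega_g)+L+2K+\log2 .
\]
Both $A$ and $e^{-itH/\hbar}$ are contractions which commute with
$\cN$. Hence the left hand side differs from
$\Tr[\Gamma_t\,\cN(\alpha)]=\sum_jx_j\alpha_j$ by at most
\[
2\|\alpha\|\,\|\cN\Gamma_0^{1/2}\|_\HS\,
\|(e^{-itH/\hbar}-A)\Gamma_0^{1/2}\|_\HS\leq cN^{-2}\log N\leq c .
\]
Moreover,
$z_j(1-\tilde y_j+\tilde y_je^{\alpha_j})=1-y_j+y_je^{\alpha_j-b_j}$.
With (\ref{tilt}) we arrive at
\begin{equation} \label{linear}
\sum_j\left[x_j\alpha_j-y_jb_j
-\log\left(1-y_j+y_je^{\alpha_j-b_j}\right)\right]
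\leq I(\Gamma_0)+2K+c .
\end{equation}

\noindent{\em Conjugacy:}
For $y\in[0,1]$ and $s\in\R$,
\[
\log(1-y+ye^s)=\max_{0\leq r\leq1}\left[rs-\sigma(r|y)\right].
\]
The convexity of $\sigma-C$, and then that of $C$, imply for all
$r,x\in[0,1]$ that
\begin{align*}
\sigma(r|y)&\geq C(r)-C(y)-C'(y)(r-y)\\
&\geq C(x)+C'(x)(r-x)-C(y)-C'(y)(r-y).
\end{align*}
For $s=C'(x)-C'(y)$ the terms containing $r$ cancel, and
\[
\log\left(1-y+ye^{C'(x)-C'(y)}\right)\leq xC'(x)-yC'(y)-C(x)+C(y).
\]
Thus the $j$th term on the left of (\ref{linear}) is at least
$C(x_j)-C(y_j)$, which proves the theorem.
\prfe

\begin{remark}{\rm
For $C=\sigma$, Theorem~\ref{casimir} holds without the last term,
because it then reduces to $I(\Gamma_t)\geq0$. This is why Fermi-Dirac
states are stable for all times. For the other Casimir functions no
such conservation law is available. In the cases (K1) and (K2) our
bound allows them to grow by $N^\delta$ per unit time, while kinetic
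theory predicts a rate of order one.}
\end{remark}

\end{document}
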